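\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmintro}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\U}{\mathrm{U}}
\newcommand{\RO}{\mathrm{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
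\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[The De Concini--Kac--Procesi conjecture for symmetric pairs]{The De Concini--Kac--Procesi conjecture for quantum symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Irreducible representations of an $\imath$quantum group at a root of unity of odd order $\ell$ lie over the symplectic leaves of a Poisson homogeneous space. Song and Zhang conjectured that the dimension of a representation over a leaf $L$ is divisible by $\ell^{\dim L/2}$. In this paper, we prove the conjecture for all symmetric pairs when $\ell$ is prime to the bad primes. In classical types this covers every odd $\ell$. In the remaining cases we prove it up to a factor independent of $\ell$. The proof passes to the fibers of the Chevalley group scheme at the primes dividing $\ell$.
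\end{abstract}

\maketitle

\section{Introduction}

\subsection{Quantum groups at roots of unity}
Let $\fg$ be a complex semisimple Lie algebra with simply connected group $G$. Let $\zeta$ be a root of unity of odd order $\ell>1$, where $3\nmid\ell$ if $\fg$ has a factor of type $G_2$. We call $\ell$ \emph{good} if no bad prime of $\fg$ divides it. This only excludes multiples of $3$ for factors of type $F_4$, $E_6$, $E_7$, $E_8$, and multiples of $5$ for factors of type $E_8$.

De Concini, Kac and Procesi attached a conjugacy class $C\subset G$ to each irreducible representation of the quantum group $\U_\zeta$. They conjectured that its dimension is divisible by $\ell^{\dim C/2}$ \cite[Conjecture 6.8]{DCKP}. This is the quantum counterpart of the Kac--Weisfeiler conjecture for modular Lie algebras, which was proved by Premet \cite{Pr}.

\subsection{Quantum symmetric pairs}
Let $\theta$ be an involution of $\fg$, with eigenspace decomposition $\fg=\fk\oplus\fp$. The associated $\imath$quantum group $\U^\imath\subset\U$ is a coideal subalgebra quantizing the enveloping algebra of $\fk$. Song and Zhang \cite{SZ} showed that its specialization $\U^\imath_\zeta$ is free of rank $\ell^{\dim\fk}$ over a central subalgebra $\BC[\CX]$, where $\CX$ is a Poisson homogeneous space. Each irreducible representation thus factors through the fiber $\U^\imath_y$ at a point $y\in\CX$.

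They also proposed an extension of the De Concini--Kac--Procesi conjecture \cite[Conjecture 5]{SZ}. In terms of the symplectic leaf $L$ through $y$, it asks that $\ell^{\dim L/2}$ divide the dimension of every irreducible $\U^\imath_y$-module. Our main result is the following.

\begin{thmintro}[Theorem~\ref{thm:main}]\label{thm:1}
Let $\theta$ be any involution of $\fg$. Let $L\subset\CX$ be a symplectic leaf, let $y\in L$, and let $M$ be a finite-dimensional $\U^\imath_y$-module.
\begin{enumerate}
\item If $\ell$ is good, then $\ell^{\dim L/2}$ divides $\dim M$.
\item If $\ell$ is good, then $\U^\imath_y$ is a matrix algebra of size $\ell^{\dim L/2}$ over an algebra of dimension $\ell^{\dim\fk-\dim L}$.
\item For every $\ell$, the number $\ell^{\dim L/2}$ divides $\kappa\dim M$, where $\kappa$ is a positive integer depending only on $\fg$.
\end{enumerate}
\end{thmintro}

This settles the conjecture in full for $\fg$ of types $A$, $B$, $C$, $D$ and $G_2$, and for good $\ell$ in the other four types. When $\ell$ is not good, we do not know whether $\kappa$ can be removed.

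\subsection{Passing to the Chevalley group scheme}
Our use of integral forms and of an Iwasawa decomposition parallels the construction of symmetric subgroup schemes by Song \cite{So25}, which extends Lusztig's construction \cite{Lu09} of the Chevalley group scheme $\G$. There, one integral form of a quantized coordinate algebra governs both the quantum object and the group in each characteristic. An Iwasawa decomposition, valid after any base change, then carries properties of $\G$ over to the symmetric pair.

We use such an integral form to compute dimensions of complex representations in characteristic $p$, for each prime $p$ dividing $\ell$. The relevant coordinate algebra is the reflection equation algebra $\CR$, twisted by a diagram involution $\sigma$ determined by $\theta$. At $q=\zeta$ it contains $\BC[G]$ as a central subalgebra, and it carries an action of a small quantum group $\fu$.

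\begin{thmintro}[Theorem~\ref{thm:equiv}]\label{thm:2}
Let $\ell$ be good. Let $\CI$ be a finite-dimensional $\fu$-equivariant $\CR_\zeta$-module on which $\BC[G]$ acts through a point $x$. Then $\ell^{\dim C_x}$ divides $\dim\CI$, where $C_x$ is the $\sigma$-twisted conjugacy class of $x$.
\end{thmintro}

The idea is clearest when $\ell=p^a$ and $x$ is integral at $p$. Then $\zeta$ reduces to $1$, so a lattice in $\CI$ reduces to a sheaf of finite length on $\G_{\overline{\BF}_p}$. This sheaf is equivariant for the $a$-th Frobenius kernel. Its length is therefore a multiple of the length of an orbit, which is $p^{a\dim C_x}$ when the stabilizer is reduced and has the expected dimension.

To deduce Theorem~\ref{thm:1}, we attach an equivariant module to an irreducible $\U^\imath_y$-module $M$ by means of the universal $K$-matrix. The Iwasawa decomposition shows that it has dimension $(\dim M)^2\ell^{\dim\fp}$.

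\subsection{Historical remarks}
For $\U_\zeta$ itself, the conjecture was proved for spherical classes by Cantarini, Carnovale and Costantini \cite{CCC}. Sevostyanov \cite{Se} treated all classes, under restrictions on $\ell$, by means of $q$-W-algebras. For $\imath$quantum groups, Song and Zhang \cite{SZ} determined the dimensions over the leaves of maximal dimension. We know of no earlier general result for the other leaves.

Degenerating $\End(M)$ to a commutative algebra with symmetries is an idea of Premet and Skryabin \cite{PS}, who used it for restricted Lie algebras. Our degeneration is in mixed characteristic, and rests on Lusztig's comparison of quantum groups at roots of unity with modular groups \cite{Lu90}. Frobenius centers of reflection equation algebras, and moment maps compatible with them, appear in \cite{GJS}. Lemma~\ref{le:move} is an instance of the de-equivariantization of Arkhipov and Gaitsgory \cite{AG}.

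\section{Preliminaries}

\subsection{Quantum groups}

\subsubsection{Definitions}
Let $\alpha_i$ $(i\in I)$ be the simple roots, and let $Q\subset P$ be the root and weight lattices. Short roots have square length $2$. Let $\G$ be the simply connected Chevalley group scheme, with maximal torus $T$ and opposite Borel subgroups $B_\pm$. We write $A[\G]$ for its coordinate ring over a ring $A$.

Fix a sufficiently divisible integer $D$ and a root $\zeta^{1/D}$, and set $\A=\BZ[q^{\pm1/D}]$. Let $\U$ be the quantum group with generators $E_i$, $F_i$ and $K_\mu$ $(\mu\in P)$. We follow the conventions of \cite{Lu93}, so that
\[
\Delta(E_i)=E_i\otimes1+K_{\alpha_i}\otimes E_i,\qquad
\Delta(F_i)=1\otimes F_i+F_i\otimes K_{\alpha_i}^{-1}.
\]
For an $\A$-algebra $A$, let ${}_A\dot\U$ be the modified quantum group. Let $\mathcal C_A$ be the category of unital ${}_A\dot\U$-modules that are finitely generated and projective over $A$. Its braiding is
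\[
c_{V,W}=\Theta\circ q^{-(\mathrm{wt},\mathrm{wt})}\circ\mathrm{flip}=\mathrm{flip}\circ R_{12}.
\]
Up to signs and powers of $q$ in the coefficients, $\Theta$ is the ordered product, over the positive roots $\beta$, of the series
\begin{equation}\label{eq:theta}
\sum_{n\ge0}(q_\beta-q_\beta^{-1})^n[n]_\beta!\;F_\beta^{(n)}\otimes E_\beta^{(n)}.
\end{equation}

Let $\RO_A$ be the quantized coordinate algebra, spanned by the dual canonical basis of ${}_A\dot\U$. At $q=1$ it is $A[\G]$ \cite{Lu09}. Write $V(\lambda)$ and $H^0(\lambda)$ for the Weyl and dual Weyl modules. We recall the Peter--Weyl filtration (cf. \cite[Chapter 29]{Lu93}).

(a) \emph{Let $\pi$ be a lower set of dominant weights for the dominance order. There is a subset of the dual canonical basis whose span $\RO_A(\pi)$ is, for every field $A$, the span of the matrix coefficients of all modules whose dominant weights lie in $\pi$. It has a filtration with subquotients $H^0(\lambda)\otimes V(\lambda)^*$, one for each $\lambda\in\pi$.}

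\subsubsection{Small quantum groups}
Suppose that $A$ is a domain in which $q$ has order $m$ dividing $\ell$. The quantum Frobenius map $\Fr_m$ goes from ${}_A\dot\U$ to the corresponding algebra at $q=1$. It sends $E_\beta^{(mn)}1_{m\lambda}$ and $F_\beta^{(mn)}1_{m\lambda}$ to $e_\beta^{(n)}1_\lambda$ and $f_\beta^{(n)}1_\lambda$, and it kills the other elements $E_\beta^{(n)}1_\lambda$, $F_\beta^{(n)}1_\lambda$ \cite{Lu90,Lu93}. It gives a pullback $\Fr_m^*$ of representations, and an embedding $\Fr_m^*:A[\G]\to\RO_A$ with torsion-free cokernel.

Let $Q\subset\Lambda\subset P$ be a lattice, and let $\G_\Lambda$ be the quotient of $\G$ with character lattice $\Lambda$. The small quantum group $\fu_\Lambda$ is the Hopf algebra at $q=\zeta$ with basis
\begin{equation}\label{eq:pbw}
\prod_\beta F_\beta^{(r_\beta)}\cdot1_{\nu}\cdot\prod_\beta E_\beta^{(s_\beta)},\qquad
0\le r_\beta,s_\beta<\ell,\quad\nu\in\Lambda/\ell\Lambda,
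\end{equation}
where $1_\nu=\sum_{\lambda\in\nu}1_\lambda$. This basis spans a Hopf order over $\BZ[\zeta]$, namely the intersection of $\fu_\Lambda$ with the completed integral form of $\dot\U$.

Let $\RO^\Lambda_\zeta\subset\RO_\zeta$ be spanned by the coefficients of the modules with weights in $\Lambda$. Restriction gives a surjection of Hopf algebras $\RO_\zeta^\Lambda\to\fu_\Lambda^*$. The invariants of $\fu_\Lambda$ under translation form the central subalgebra $\Fr_\ell^*\BC[\G_\Lambda]$ (cf. \cite{DCL,AG}). The theorem of Kreimer and Takeuchi \cite[Theorem 1.7]{KT} and its proof give the following.

(b) \emph{The algebra $\RO^\Lambda_\zeta$ is a finite projective Hopf--Galois extension of $\BC[\G_\Lambda]$. Let $\mathrm{tr}$ be the action of a nonzero integral of $\fu_\Lambda$. There are finitely many $z_j,z'_j\in\RO^\Lambda_\zeta$ such that $z=\sum_jz'_j\,\mathrm{tr}(z_jz)$ for all $z\in\RO^\Lambda_\zeta$.}

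\subsubsection{The De Concini--Kac form}
Let $\bA$ be the local ring of $\BC[q^{\pm1/D}]$ at $\zeta^{1/D}$. Let $\U_\bA$ be the $\bA$-algebra generated by the $E_i,F_i,K_\mu$, and let $\U_\zeta$ be its specialization. The elements $E_\beta^\ell,F_\beta^\ell,K_{\ell\mu}$ generate a central Hopf subalgebra $Z_0\subset\U_\zeta$. Set $G^*=\Spec Z_0$.

For $W\in\mathcal C_\bA$, formula \eqref{eq:theta} shows that $R_{12}$ and $R_{21}$ define elements of $\U_\bA\otimes\End(W)$. They are compatible with the Frobenius map \cite{DCKP,DCL}.

(c) \emph{For $W=\Fr_\ell^*V$, these elements lie in $Z_0\otimes\End(V)$. Their values at $b\in G^*$ are the actions of elements $b_-\in B_-$ and $b_+\in B_+$, respectively. The pairs $(b_+,b_-)$ which occur are exactly those with equal images in $T$.}

\subsection{The $\imath$quantum groups}

\subsubsection{Definitions}
Let $(I=I_\bullet\sqcup I_\circ,\tau)$ be the Satake diagram of $\theta$. Let $w_0$ and $w_\bullet$ be the longest Weyl group elements for $I$ and $I_\bullet$, so that $\theta=-w_\bullet\tau$ on $P$. Put $\sigma=-w_0\tau$ and $w=w_\bullet w_0$. Then $\sigma$ is a diagram automorphism with $\sigma^2=1$, and it acts on $\U$ and on $\G$. With $\mathfrak t=\mathrm{Lie}\,T$, we have
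\begin{equation}\label{eq:dimp}
\theta=\sigma w,\qquad\dim\fp=\mathrm{length}(w)+\dim\mathfrak t^{-\theta}.
\end{equation}

The right coideal subalgebra $\U^\imath\subset\U$ is generated by
\[
B_i=F_i+\varsigma_iT_{w_\bullet}(E_{\tau i})K_{\alpha_i}^{-1}\ \ (i\in I_\circ),\qquad
B_j=F_j,\ E_j\ \ (j\in I_\bullet),\qquad K_\mu\ \ (\mu\in P^\theta).
\]
We take $\sigma$-invariant parameters $\varsigma_i\in\pm q^\BZ$ as in \cite[Definition 3.5]{BW}. Other admissible parameters are reached by a torus automorphism and a twist by a character of $\U^\imath$, so this choice is harmless. Set $\U^\imath_\bA=\U^\imath\cap\U_\bA$, and let $\U^\imath_\zeta\subset\U_\zeta$ be its specialization (cf. \cite{So24,SZ}).

\subsubsection{The Frobenius center}
The algebra $Z_0$ is isomorphic to the De Concini--Kac form at $q=1$, with $K_{\ell\mu}$ corresponding to $K_\mu$. Let $Z_0^\imath\subset Z_0$ correspond to the $\imath$quantum group at $q=1$. We need the following results of \cite{SZ}.

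(d) \emph{The algebra $Z_0^\imath$ lies in $\U^\imath_\zeta$, and $\U^\imath_\zeta$ is free over it of rank $\ell^{\dim\fk}$. It is a right coideal subalgebra of $Z_0$, and $\CX=\Spec Z_0^\imath$ is a Poisson homogeneous space of $G^*$ of dimension $\dim\fk$.}

The Poisson bracket is obtained by dividing commutators of lifts by $q-\zeta$. We note that $Z_0^\imath=Z_0\cap\U^\imath_\zeta$. Indeed, filter by the degree in the $F_i$. The leading terms of both algebras are the polynomials in all $F_\beta^\ell$, the $E_\beta^\ell$ with $\beta$ supported on $I_\bullet$, and the $K_{\ell\mu}$ with $\mu\in P^\theta$.

By the theorem of Brown and Gordon \cite[Theorem 4.2]{BG}, we have the following.

(e) \emph{If $y,y'\in\CX$ lie in the same symplectic leaf, then $\U^\imath_y\cong\U^\imath_{y'}$.}

\subsubsection{The universal $K$-matrix}
Write $W^\sigma$ for the twist of a module $W$ by $\sigma$. The next statement combines the construction of Balagovi\'c and Kolb \cite{BK}, the integrality theorem of Bao and Wang \cite[Theorem 5.3]{BW}, and a theorem of Kolb \cite[\S3]{Ko}.

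(f) \emph{There are natural $\U^\imath_\bA$-linear isomorphisms $\CK_W:W\to W^\sigma$, for $W\in\mathcal C_\bA$, such that}
\begin{equation}\label{eq:K}
\CK_{V\otimes W}=(\CK_V\otimes1)\,c_{W^\sigma,V}\,(\CK_W\otimes1)\,c_{V,W}.
\end{equation}
\emph{They are given by an element of the completion of ${}_\bA\dot\U$, which maps the weight space $\mu$ into the sum of the weight spaces $\ge w\mu$. The operator $c_{W^\sigma,V}(\CK_W\otimes1)c_{V,W}$ is the action of an element $\CK^\imath_W\in\U^\imath\otimes\End(W)$.}

\subsection{The reflection equation algebra}
Let ${}^*W$ be the dual module for which the evaluation $W\otimes{}^*W\to A$ is linear. Let $\CR_A$ be the space $\RO_A$, with the ${}_A\dot\U$-action that makes the matrix coefficient maps $W\otimes{}^*(W^\sigma)\to\CR_A$ linear. Let $\BK_W\in\CR_A\otimes\End(W)$ be the matrix of coefficients of $W$. There is a unique product on $\CR_A$ such that
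\begin{equation}\label{eq:RE}
\BK_{V\otimes W}=(\BK_V\otimes1)\,c_{W^\sigma,V}\,(\BK_W\otimes1)\,c_{V,W}
\quad\text{in }\CR_A^{\mathrm{op}}\otimes\End(V\otimes W).
\end{equation}
This is the twisted reflection equation algebra (cf. \cite{DCM}). It is an associative ${}_A\dot\U$-module algebra, and its formation commutes with base change. A product of coefficients of $V$ and $W$ is a coefficient of $V\otimes W$.

The weights of $\CR_A$ lie in $\Lambda=Q+(1-\sigma)P$. From now on $\Lambda$ denotes this lattice, and we set $\fu=\fu_\Lambda$ and $\overline\G=\G_\Lambda$.

\subsection{Twisted conjugacy classes}
The group $\G$ acts on itself by $g\cdot x=\sigma(g)xg^{-1}$, and this action factors through $\overline\G$. It is conjugation on the coset $\sigma\G\subset\G\rtimes\langle\sigma\rangle$. We write $C_x$ for the orbit of $x$.

Let $\gamma$ be a $\sigma$-invariant cocharacter of $T$. Its centralizer $\bH\subset\G$ is a $\sigma$-stable Levi subgroup. Let $\overline\bH$ be the image of $\bH$ in $\overline\G$. For a geometric point $h$ of $\bH$, let $\overline\bH_h$ be its scheme-theoretic stabilizer in $\overline\bH$.

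(g) \emph{Over an algebraically closed field, the elements of $\sigma\bH$ with a given characteristic polynomial in a faithful representation of $\bH\rtimes\langle\sigma\rangle$ form finitely many $\bH$-classes.}

This follows from the Jordan decomposition and the finiteness of the number of unipotent classes in a possibly disconnected reductive group \cite[I.4.1]{Sp}.

\section{Equivariant modules}

\subsection{The central subalgebra}

\begin{lemma}\label{le:center}
Let $k$ be an algebraically closed field over $\A$ in which $q$ has order $m\mid\ell$. There is a central embedding of algebras $\iota_m:k[\G]\to\CR_k$ of the following form. If $f$ is a coefficient of a representation with weights in $\lambda+Q$, then
\[
\iota_m(f)=\psi(\lambda)\Fr_m^*(f),
\]
where $\psi$ is a function from $P/Q$ to the roots of unity. Two such embeddings differ by translation by a central element of $\G(k)$. The algebra ${}_k\dot\U$ acts on the image through $\Fr_m$ and twisted conjugation.
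\end{lemma}

\begin{proof}
Let $V$ be the Frobenius pullback of a representation with weights in $\lambda+Q$, and let $W\in\mathcal C_k$ have weights in $\mu+Q$. The terms of \eqref{eq:theta} with $n\ge m$ vanish. The divided powers with $0<n<m$ act on $V$ by zero. Hence each braiding between $V$ and $W$ is a scalar multiple of the flip.

Apply \eqref{eq:RE} to $V\otimes W$ and to $W\otimes V$. For coefficients $z$ of $V$ and $z'$ of $W$, it shows that their product in $\RO_k$ is $q^{-m(\lambda+\sigma\lambda,\mu)}$ times their product in $\CR_k$, taken in either order. In particular $z$ is central in $\CR_k$.

On $\Fr_m^*k[\G]$ the two products differ by the symmetric bicharacter $q^{-m^2(\lambda+\sigma\lambda,\lambda')}$ of $P/Q$. The roots of unity in $k$ form a divisible group, so this bicharacter is a coboundary. This gives $\psi$, uniquely up to a character of $P/Q$. The last assertion follows from the definition of the action.
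\end{proof}

Fix $\iota=\iota_\ell:\BC[\G]\to\CR_\zeta$.

\begin{definition}
An \emph{equivariant module at $x\in G$} is a finite-dimensional module over the smash product $\CR_\zeta\#\fu$ on which $\iota(f)$ acts by $f(x)$, for all $f\in\BC[\G]$.
\end{definition}

\begin{lemma}\label{le:move}
If there is an equivariant module of dimension $n$ at $x$, then there is one at every point of $C_x$.
\end{lemma}

\begin{proof}
Let $\CI$ be such a module. Regard it as a right $\fu^*$-comodule and form the cotensor product
\[
\mathcal N=\CI\,\square_{\fu^*}\RO^\Lambda_\zeta\subset\CI\otimes\RO^\Lambda_\zeta.
\]
By (b) we have $\mathcal N\otimes_{\BC[\overline\G]}\RO^\Lambda_\zeta\cong\CI\otimes\RO^\Lambda_\zeta$. Hence $\mathcal N$ is projective of rank $n$ over $\BC[\overline\G]$.

The algebra $\CR_\zeta$ acts on $\mathcal N$ through its coaction $\CR_\zeta\to\CR_\zeta\otimes\RO^\Lambda_\zeta$, and $\fu$ acts by right translation on the second factor. This makes $\mathcal N$ a module over $\CR_\zeta\#\fu$. Both actions commute with $\BC[\overline\G]$, which is central and $\fu$-invariant. By Lemma~\ref{le:center}, $\iota(f)$ acts as the function $g\mapsto f(g^{-1}\cdot x)$. So the fiber of $\mathcal N$ at $g$ is an equivariant module at $g^{-1}\cdot x$.
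\end{proof}

\subsection{Reduction of twisted classes}
For the rest of this section, fix a prime $p\mid\ell$ and write $\ell=p^am$ with $p\nmid m$. We identify $\BC$ with $\overline\BQ_p$ and set $\BF=\overline\BF_p$. The image of $\zeta$ in $\BF$ has order $m$.

\begin{lemma}\label{le:reduction}
Every twisted class in $G$ contains an element $x=\gamma(\epsilon^\ell)h$ with the following properties:
\begin{enumerate}
\item $\gamma$ is a $\sigma$-invariant cocharacter, and $\epsilon$ is a nonzero element of the maximal ideal of $\overline\BZ_p$;
\item $h\in\bH(\overline\BZ_p)$, where $\bH$ is the centralizer of $\gamma$;
\item the reduction $\bar h\in\bH(\BF)$ satisfies $\dim\overline\bH_{\bar h}\le\dim G-\dim C_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[\S7]{St} and the decomposition $T=T^\sigma\cdot(1-\sigma)T$, we may take $x=sn$, where $s\in T^\sigma$ and $n\in B_+$ is unipotent and commutes with $\sigma s$. The valuation of $s$ is a $\sigma$-invariant rational cocharacter. Hence $s=\gamma(\epsilon^\ell)s_0$, with $\gamma,\epsilon$ as in (1) and $s_0\in T(\overline\BZ_p)$. We allow $\gamma=0$.

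Since $n$ commutes with $s^2$, only roots $\alpha$ with $\alpha(s^2)=1$ occur in $\log n$. These are orthogonal to $\gamma$, so $n\in\bH$. After conjugating by the value at a high power of $p$ of the sum of the positive coroots, we may assume that $n$ is integral. Then $h=s_0n$ satisfies (2).

Let $\fo$ be the ring of integers of a finite extension of $\BQ_p$ over which $h$ is defined. Let $\mathcal Y$ be the closure in $\bH_\fo$ of the twisted $\bH$-class of $h$, and let $r$ be the dimension of this class. Then $\mathcal Y$ is flat over $\fo$, and its special fiber is nonempty, $\bH$-stable and of dimension $r$. By (g), the special fiber is a finite union of classes. So it contains a point whose class has dimension $r$.

By flatness this point lifts to $h_1\in\mathcal Y(\overline\BZ_p)$. By semicontinuity the class of $h_1$ has dimension at least $r$. It lies in the closure of the class of $h$, so the two classes coincide. Since $\gamma(\epsilon^\ell)$ is central in $\bH$, we may replace $h$ by $h_1$. Now $\dim\overline\bH_{\bar h}=\dim\overline\bH_h$, and $\overline\bH_h$ fixes $x$. This gives (3).
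\end{proof}

Let $\mathbf Z$ be a group scheme of finite type over $\BF$, and let $e(\mathbf Z)$ be the length of its local ring at a generic point. The completed local ring at the identity is a power series ring tensored with a truncated polynomial ring \cite[III, \S3, no.~6]{DG}. It follows that $e(\mathbf Z)$ is a power of $p$, and that the $a$-th Frobenius kernel $\mathbf Z_a$ satisfies
\begin{equation}\label{eq:order}
|\mathbf Z_a|\ \text{ divides }\ e(\mathbf Z)\,p^{a\dim\mathbf Z}.
\end{equation}

Let $\kappa_p$ be the largest value of $e(\overline\bH_h)$, over all $\bH$ as above and all $h\in\bH(\BF)$. It is finite, because these stabilizers are fibers of finitely many morphisms of finite type. It depends only on $\fg$, $\sigma$ and $p$.

\begin{lemma}\label{le:smooth}
If the odd prime $p$ is good for $\fg$, then $\kappa_p=1$.
\end{lemma}

\begin{proof}
The fixed points of a torus, or of an involution, on a smooth $\BF$-group are smooth. The group $\overline\bH_h$ is the centralizer of $\gamma$ in $\overline\G_h$. So it suffices to show that $\overline\G_h$ is smooth. We may assume that $\sigma$ is transitive on the simple factors. If it swaps two factors, projection to one of them identifies $\overline\G_h$ with a stabilizer for ordinary conjugation by the adjoint group of that factor. Hence we may assume that $\G$ is simple.

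Outside type $A$ the prime $p$ is very good. Then $\G\to\overline\G$ is \'etale, and centralizers in $\G$ are smooth \cite[Theorem 1.2]{BMRT}. The stabilizer $\G_h$ is the fixed point scheme of $\sigma h$ on the centralizer of $(\sigma h)^2$, so it is smooth.

Let $\G=SL_n$. Centralizers in $GL_n$ are smooth, being unit groups of algebras. If $\sigma=1$, then $\overline\G_h$ is the quotient of such a centralizer by $\mathbb G_m$. If $\sigma\ne1$, then the kernel of $\G\to\overline\G$ has order at most $2$. Extend $\sigma$ to $GL_n$ so that it inverts the determinant. The stabilizer in $GL_n$ is smooth by the argument above. On it we have $\det^2=1$, so $\G_h$ is an open subgroup of it.
\end{proof}

\subsection{The finiteness condition}
Let $x=\gamma(\epsilon^\ell)h$ be as in Lemma~\ref{le:reduction}, and let $\CI$ be an equivariant module at $x$. Choose a finite extension $E$ of $\BQ_p$, with ring of integers $\fo$, over which $\zeta^{1/D}$, $\epsilon$, $h$, $\iota$, $\CI$ and the data in (b) for the lattice $P$ are defined. We regard $\CI$ as an $E$-vector space.

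When $\gamma\ne0$, the point $x$ is not integral and $\CR_\fo$ preserves no lattice in $\CI$. We therefore pass to a Rees algebra. For $n\ge0$, let $\pi_n$ be the set of dominant weights all of whose Weyl conjugates $\mu$ satisfy $\langle\mu,\gamma\rangle\ge-n$. Write $\RO_{A,\le n}=\RO_A(\pi_n)$, and use the same notation for $\CR_A$ and $A[\G]$. By (a), these filtrations are multiplicative, stable under ${}_A\dot\U$, and compatible with base change. Moreover $\Fr_\ell^*$ maps $\fo[\G]_{\le n}$ into $\RO_{\fo,\le\ell n}$, and likewise for $\Fr_m^*$ over $\BF$. Set
\[
\widetilde\CR_A=\bigoplus_{n\ge0}\CR_{A,\le n}\,t^n,
\]
and let $\widetilde\CR_\fo$ act on $\CI$ by $t\mapsto\epsilon$.

For $f\in A[\G]$, define $f_j\in A[\G]$ by $f(\gamma(s)g)=\sum_js^jf_j(g)$. If $f\in A[\G]_{\le n}$, then $f_j=0$ for $j<-n$. Let $\fu_\fo$ be the $\fo$-span of the basis \eqref{eq:pbw}.

\begin{proposition}\label{prop:lattice}
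There is an $\fo$-lattice $\CI_\fo\subset\CI$ stable under $\widetilde\CR_\fo$ and $\fu_\fo$.
\end{proposition}

\begin{proof}
Suppose that $\Fr_\ell^*(f)\in\RO_{\fo,\le n}$. Then $f\in\fo[\G]$, and $f_j=0$ for $\ell j<-n$. Hence
\begin{equation}\label{eq:bound}
\epsilon^nf(x)=\sum_j\epsilon^{n+\ell j}f_j(h)\in\fo.
\end{equation}

Now use (b) for the lattice $P$. The map $\mathrm{tr}$ preserves the filtration. So there is an integer $N$ such that, for all $n$ and all $z\in\RO_{\fo,\le n}$, the elements $p^N\mathrm{tr}(z_jz)$ lie in $\RO_{\fo,\le n+N}$. They also lie in the image of $\Fr_\ell^*$. By the proof of Lemma~\ref{le:center}, multiplication by such elements is the same in $\RO_E$ and in $\CR_E$, up to roots of unity on the components of the $P/Q$-grading.

The formula $z=\sum_jz_j'\,\mathrm{tr}(z_jz)$ and \eqref{eq:bound} now show that $\epsilon^nz$ acts on $\CI$ as a linear combination, with coefficients in $(p\epsilon)^{-N}\fo$, of the finitely many components of the $z'_j$. Thus the image of $\widetilde\CR_\fo$ in $\End(\CI)$ is a finitely generated $\fo$-module. For any lattice $\CI'\subset\CI$, we can take $\CI_\fo=\widetilde\CR_\fo\,\fu_\fo\,\CI'$.
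\end{proof}

\subsection{The special fiber}
Set $\CI_\BF=\CI_\fo\otimes_\fo\BF$ and $\fu_\BF=\fu_\fo\otimes_\fo\BF$. Lemma~\ref{le:center}, applied over $\BF$, gives a commutative subalgebra
\[
S=\bigoplus_{n\ge0}\iota_m\big(\BF[\G]_{\le n}\big)\,t^{mn}\subset\widetilde\CR_\BF.
\]
It is in general larger than the reduction of the central subalgebra in characteristic zero, and this is the source of the divisibility.

The group $\overline\G_\BF$ acts on $S$ by twisted conjugation, and $\fu_\BF$ acts through $\Fr_m$. The nonzero images under $\Fr_m$ of the elements \eqref{eq:pbw} are the monomials
\[
\prod_\beta f_\beta^{(r_\beta)}\cdot1_\nu\cdot\prod_\beta e_\beta^{(s_\beta)},\qquad
0\le r_\beta,s_\beta<p^a,\quad\nu\in\Lambda/p^a\Lambda.
\]
These form a basis of the distribution algebra of the Frobenius kernel $\overline\G_a$. Hence $\fu_\BF$ acts on $S$ through a surjection onto $\mathrm{Dist}(\overline\G_a)$.

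Each $h'\in\bH(\BF)$ defines a character
\[
\chi_{h'}:S\to\BF,\qquad\iota_m(f)\,t^{mn}\mapsto f_{-n}(h').
\]

\begin{lemma}\label{le:support}
There is $h'\in\bH(\BF)$ such that $\ker\chi_{h'}$ acts nilpotently on $\CI_\BF$ and $\dim\overline\bH_{h'}\le\dim G-\dim C_x$.
\end{lemma}

\begin{proof}
Let $F$ be the Frobenius endomorphism of $\G_\BF$. Over $\BF$ we have $\Fr_\ell^*=\Fr_m^*\circ(F^a)^*$. So $\iota_m\circ(F^a)^*$ and the reduction of $\iota$ are two multiplicative rescalings of the same map. They differ by translation by a central element $g_1$.

Let $f\in\BF_p[\G]_{\le n}$, and choose a lift $\tilde f\in\BZ[\G]_{\le n}$. The element $\iota(\tilde f)t^{\ell n}$ acts on $\CI_\fo$ by $\epsilon^{\ell n}\tilde f(x)$, which reduces to $f_{-n}(\bar h)$. Since $(F^a)^*f=f^{p^a}$, the element $(\iota_m(f)t^{mn})^{p^a}$ acts on $\CI_\BF$ by $f_{-n}(g_1\bar h)$.

Choose $h'$ with $F^a(h')=g_1\bar h$. Then $f_{-n}(g_1\bar h)=f_{-n}(h')^{p^a}$, so $\iota_m(f)t^{mn}-f_{-n}(h')$ acts nilpotently. These elements generate $\ker\chi_{h'}$. Finally, neither $F$ nor a central translation changes the dimension of a stabilizer.
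\end{proof}

\begin{lemma}\label{le:stab}
The scheme-theoretic stabilizer of $\chi_{h'}$ in $\overline\G_\BF$ is contained in $\overline\bH_{h'}$.
\end{lemma}

\begin{proof}
We may work in $\G_\BF$. Let $V$ be a representation whose smallest $\gamma$-weight is $-n$, and let $e_V$ be the projection onto that weight space. The character $\chi_{h'}$ sends the matrix of coefficients of $V$, placed in degree $mn$, to $e_Vh'$. So a point $g$ of the stabilizer, with values in any $\BF$-algebra, satisfies
\begin{equation}\label{eq:stab}
\sigma(g)\,e_Vh'=e_Vh'\,g\qquad\text{for all }V.
\end{equation}
As $h'$ commutes with $e_V$, it follows that $\sigma(g)$ preserves the image of every $e_V$, and that $g$ preserves the kernel.

Let $\mathbf P_-$ and $\mathbf P_+$ be the parabolic subgroups defined by the roots with $\langle\alpha,\gamma\rangle\le0$ and $\langle\alpha,\gamma\rangle\ge0$. The subgroup scheme preserving all the images contains $\mathbf P_-$. Choose positive roots for which $-\gamma$ is dominant, and take for $V$ a Weyl module of large highest weight. No negative root vector kills its highest weight vector. So this subgroup scheme has the same Lie algebra as $\mathbf P_-$, and therefore equals $\mathbf P_-$. Dually, the subgroup scheme preserving all the kernels is $\mathbf P_+$. Both are $\sigma$-stable, so $g$ lies in $\mathbf P_-\cap\mathbf P_+=\bH$.

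By \eqref{eq:stab}, the points $\sigma(g)h'$ and $h'g$ of $\bH$ agree on all the modules $e_VV$. The common kernel of these modules meets $T$ trivially, since their weights span $P$. Its Lie algebra contains no root vector, by the same choice of $V$. So it is \'etale and normal, hence central, hence trivial. Therefore $\sigma(g)h'=h'g$.
\end{proof}

Let $\kappa$ be the least common multiple of the numbers $\kappa_p$, over all odd bad primes $p$ and all diagram involutions $\sigma$.

\begin{theorem}\label{thm:equiv}
Let $\CI$ be an equivariant module at $x\in G$. Then $\ell^{\dim C_x}$ divides $\kappa\dim\CI$. If $\ell$ is good, then $\ell^{\dim C_x}$ divides $\dim\CI$.
\end{theorem}

\begin{proof}
By Lemma~\ref{le:smooth}, it suffices to show that $p^{a\dim C_x}$ divides $\kappa_p\dim\CI$ for each prime $p\mid\ell$. By Lemma~\ref{le:move}, we may assume that $x$ is as in Lemma~\ref{le:reduction}. Take $\CI_\BF$ as above and $h'$ as in Lemma~\ref{le:support}.

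Let $J\subset S$ be the ideal of the $\overline\G_a$-orbit of $\chi_{h'}$. Then $S/J$ is the coordinate ring of a homogeneous space of $\overline\G_a$. So it is local, and it has no nonzero proper $\fu_\BF$-stable ideal. The group $\overline\G_a$ has order $p^{a\dim G}$. By Lemmas~\ref{le:support} and~\ref{le:stab} and \eqref{eq:order}, the order of the stabilizer divides $\kappa_p\,p^{a(\dim G-\dim C_x)}$. Hence
\[
p^{a\dim C_x}\ \text{ divides }\ \kappa_p\dim(S/J).
\]

The ideal $J$ is $\fu_\BF$-stable and acts nilpotently on $\CI_\BF$. Each quotient $J^r\CI_\BF/J^{r+1}\CI_\BF$ is a module over $(S/J)\#\fu_\BF$. We now apply a theorem of Skryabin \cite{Sk}: if a finite-dimensional Hopf algebra acts on a finite-dimensional algebra with no nonzero proper stable ideal, then every module over the smash product is projective over that algebra. As $S/J$ is local, the quotients are free over it. So $\dim(S/J)$ divides $\dim\CI_\BF=\dim\CI$.
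\end{proof}

\section{Representations of $\imath$quantum groups}

\subsection{The moment map}

\begin{lemma}\label{le:phi}
The assignment $\BK_W\mapsto\CK^\imath_W$ defines an anti-homomorphism $\phi:\CR_\bA\to\U^\imath_\bA$. For any $\U^\imath_\bA$-module $M$, the map
\[
M\otimes\CR_\bA\to M,\qquad v\otimes z\mapsto\phi(z)v,
\]
is $\U^\imath_\bA$-linear. In particular, $\phi$ sends invariants to central elements.
\end{lemma}

\begin{proof}
By (f), the entries of $\CK^\imath_W$ lie in $\U^\imath\cap\U_\bA=\U^\imath_\bA$. By \eqref{eq:K}, $\CK^\imath_W$ acts on $V\otimes W$ as $(\CK_V^{-1}\otimes1)\CK_{V\otimes W}$, which is a $\U^\imath$-linear map to $V\otimes W^\sigma$. The modules $V$ separate the elements of $\U$. So the same linearity holds for any $\U^\imath_\bA$-module in place of $V$. Contracting with ${}^*(W^\sigma)$ gives the second assertion.

The same expression shows that $\CK^\imath_{V\otimes W}=\CK^\imath_V\cdot(\Delta\otimes1)(\CK^\imath_W)$. The hexagon axioms give
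\begin{equation}\label{eq:coact}
(\Delta\otimes1)(\CK^\imath_W)=R^\sigma_{32}\,(\CK^\imath_W)_{13}\,R_{23},
\end{equation}
where the third factor of $R^\sigma_{32}$ acts on $W^\sigma$. Together these are the relations \eqref{eq:RE}. For the last assertion take $M=\U^\imath_\bA$.
\end{proof}

Specialize to $q=\zeta$. By (c), the image of $\phi\circ\iota$ lies in $Z_0\cap\U^\imath_\zeta=Z_0^\imath$. We obtain a morphism $\Phi:\CX\to G$.

\begin{proposition}\label{prop:leaf}
Every symplectic leaf $L\subset\CX$ contains a point $y$ such that $\dim C_{\Phi(y)}\ge\dim L+\dim\fp$.
\end{proposition}

\begin{proof}
By \eqref{eq:coact} and (c), we have $\Phi(yb)=\sigma(b_+)\Phi(y)b_-$ for $b\in G^*$. So the image $\Omega$ of $\Phi$ is a single $G^*$-orbit.

Let $g_0$ be the image of the base point of $\CX$. It acts on each irreducible representation $V$ as a scalar multiple of $\CK_{\Fr_\ell^*V}$. Hence $g_0\in B_+w$ by (f). The cell $B_+wB_-$ has codimension $\mathrm{length}(w)$ in $G$. The codimension of $\Omega$ in this cell is the corank of $\sigma+w$ on $\mathfrak t$. By \eqref{eq:dimp}, $\Omega$ has codimension $\dim\fp$ in $G$. Thus $\dim\Omega=\dim\CX$, and $\Phi$ has finite fibers.

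Every element of $\fg$ is a sum of elements of $\mathrm{Lie}\,B_+$ and $\mathrm{Lie}\,B_-$ with equal components in $\mathfrak t$. It follows that the twisted classes are transversal to $\Omega$. So for each twisted class $C$ meeting $\Omega$ we have
\begin{equation}\label{eq:preimage}
\dim\Phi^{-1}(C)=\dim C-\dim\fp.
\end{equation}

We next claim that every ${}_\zeta\dot\U$-invariant of $\CR_\zeta$ lifts to an invariant of $\CR_\bA$. Let $\pi$ be a finite set as in (a). Over any field, the invariants of the subquotient indexed by $\lambda$ are $\Hom(V(\sigma\lambda),H^0(\lambda))$. This space has dimension $1$ if $\sigma\lambda=\lambda$, and is zero otherwise. So the invariants of $\CR_\zeta(\pi)$ have dimension at most $|\pi^\sigma|$. The invariants of $\CR_\bA(\pi)$ form a saturated submodule, of rank $|\pi^\sigma|$ by generic semisimplicity. The claim follows.

Let $f\in\BC[\G]$ be invariant under twisted conjugation. By the claim and Lemma~\ref{le:phi}, $f\circ\Phi$ lifts to a central element of $\U^\imath_\bA$. So it is Poisson central, and hence constant on $L$. By (g), $\Phi(L)$ meets only finitely many twisted classes. For one of them, $\Phi^{-1}(C)$ contains a nonempty open subset of $L$. The proposition now follows from \eqref{eq:preimage}.
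\end{proof}

\subsection{The Iwasawa decomposition}
Put $Y=\{\mu\in P\mid\mu-\sigma\mu\in Q\}$. It contains $Q$. It also contains $P^\theta$, since $\theta\mu=\mu$ means $\sigma\mu=w\mu$. The pairing between $Y$ and $\Lambda$ is integral. It is perfect modulo $\ell$, because $P$ and $Q$ are dual at the primes dividing $\ell$.

Let $\U^Y_\zeta\subset\U_\zeta$ be the Hopf subalgebra generated by the $E_i$, $F_i$ and $K_\mu$ $(\mu\in Y)$. It contains $\U^\imath_\zeta$ and surjects onto $\fu$. Hence we can tensor a $\U^\imath_\zeta$-module on the right with a $\fu$-module.

\begin{proposition}\label{prop:iwasawa}
Let $M$ be a $\U^\imath_y$-module of finite dimension $d$. Then $M\otimes\fu$ is a free $\U^\imath_y$-module of rank $d\,\ell^{\dim\fp}$.
\end{proposition}

\begin{proof}
The algebra $Z_0^\imath$ lies in the Hopf subalgebra generated by the $E_\beta^\ell$, $F_\beta^\ell$ and $K_{\ell\mu}$ $(\mu\in Y)$. This subalgebra acts on $\fu$ by the counit. So $M\otimes\fu$ is a $\U^\imath_y$-module.

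Write $\fu=\fu^-\fu^{\ge0}$. Let $\fu_{\le n}$ be spanned by the products of at most $n$ generators $F_i$ with an element of $\fu^{\ge0}$. It is stable under left multiplication by $\fu^{\ge0}$. For every $i\in I$, the second tensor factors of $\Delta(B_i)-1\otimes F_i$ map to $\fu^{\ge0}$. By induction on $n$, the module $M\otimes\fu$ is therefore generated by $M\otimes\fu^{\ge0}$.

The elements $E_j$ $(j\in I_\bullet)$ and $K_\mu$ $(\mu\in P^\theta)$ generate a Hopf subalgebra $\mathcal H\subset\U^\imath_\zeta$. The lattice $P^\theta$ is a direct summand of $Y$. By the PBW theorem and \eqref{eq:dimp}, we have $\fu^{\ge0}=\mathcal H\fu'$ for a subspace $\fu'$ of dimension $\ell^{\dim\fp}$. With $\mathsf S$ the antipode, for $b\in\mathcal H$ we have
\[
v\otimes bu=\sum b_{(2)}\cdot\big(\mathsf S^{-1}(b_{(1)})v\otimes u\big).
\]
So $M\otimes\fu'$ generates $M\otimes\fu$, and we get a surjection $\U^\imath_y\otimes(M\otimes\fu')\to M\otimes\fu$. By (d), both sides have dimension $d\,\ell^{\dim\fg}$. Hence it is an isomorphism.
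\end{proof}

\subsection{Dimensions of representations}

\begin{theorem}\label{thm:main}
Let $L\subset\CX$ be a symplectic leaf, let $y\in L$, and let $M$ be a finite-dimensional $\U^\imath_y$-module. Then $\ell^{\dim L/2}$ divides $\kappa\dim M$. If $\ell$ is good, then $\ell^{\dim L/2}$ divides $\dim M$, and $\U^\imath_y$ is a matrix algebra of size $\ell^{\dim L/2}$ over an algebra of dimension $\ell^{\dim\fk-\dim L}$.
\end{theorem}

\begin{proof}
We may assume that $M$ is irreducible, of dimension $d$. By (e) and Proposition~\ref{prop:leaf}, we may also assume that $x=\Phi(y)$ satisfies $\dim C_x\ge\dim L+\dim\fp$.

Let $\CI$ be the internal endomorphism algebra of $M$ (cf. \cite{Os}). This is the $\fu$-module algebra characterized by
\[
\Hom_\fu(W,\CI)=\Hom_{\U^\imath_\zeta}(M\otimes W,M)\qquad\text{for all $\fu$-modules }W.
\]
Taking $W=\fu$ and using Proposition~\ref{prop:iwasawa}, we get $\dim\CI=d^2\ell^{\dim\fp}$.

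By Lemma~\ref{le:phi}, $M$ is a right $\CR_\zeta$-module whose action map is $\U^\imath_\zeta$-linear. This map corresponds to a homomorphism of $\fu$-module algebras $\CR_\zeta\to\CI$. For $f\in\BC[\G]$, the element $\iota(f)$ is $\fu$-invariant. Its image in $\CI^\fu=\End_{\U^\imath_\zeta}(M)$ is the scalar $f(x)$. Thus left multiplication makes $\CI$ an equivariant module at $x$.

By Theorem~\ref{thm:equiv}, $\ell^{\dim L+\dim\fp}$ divides $\kappa\,d^2\ell^{\dim\fp}$. So $\ell^{\dim L}$ divides $\kappa d^2$, and $\ell^{\dim L/2}$ divides $\kappa d$. If $\ell$ is good, the same holds without $\kappa$.

Finally, let $\ell$ be good. The multiplicity of an indecomposable projective module in $\U^\imath_y$ is the dimension of its head. So the regular module is a sum of $\ell^{\dim L/2}$ copies of one projective module. Taking endomorphisms gives the last assertion.
\end{proof}

\begin{remarks}
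(1) The argument also applies when $\theta$ is the identity. Then $\U^\imath=\U$, $\fp=0$, and $\CK$ is a ribbon element. This gives another proof of the original De Concini--Kac--Procesi conjecture for good $\ell$.

(2) The assumption that $\ell$ is good is used only in Lemma~\ref{le:smooth}. The factor $\kappa$ measures how far the twisted centralizers are from being reduced in characteristics $3$ and $5$.
\end{remarks}

\end{document}
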